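\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Conf}{\operatorname{Conf}}

\begin{document}
\title{Minimal generalized braids solve the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least action problem for an ideal incompressible fluid in a planar domain or on the flat torus, in Shnirelman's relaxation by generalized braids. We prove that the velocity fields which carry the fluid to a prescribed configuration, with a prescribed braiding, form a sequentially weakly closed subset of $L^2$. We show that every minimal generalized braid has a single-valued velocity, and that this velocity is a weak solution of the Euler equations with constant energy. The final configuration is not assumed to be close to the initial one.
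\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be the flat two-dimensional torus or the closure of a bounded connected Lipschitz open subset of $\R^2$, with its area $\ud x$ normalized to one. Given a smooth path $\xi=(\xi_t)_{t\in[0,1]}$ of area-preserving diffeomorphisms from $\xi_0=\operatorname{id}$ to $\xi_1=f$, Arnold's problem \cite{Ar} is to minimize
\begin{equation}\label{EqAction}
\frac12\int_0^1\int_M|u(t,x)|^2\ud x\ud t
\end{equation}
among the divergence-free fields $u$, tangent to the boundary, whose flow
\begin{equation}\label{EqFlow}
\partial_t\varphi(t,x)=u(t,\varphi(t,x))\,,\qquad\varphi(0,x)=x\,,
\end{equation}
ends at $f$ and is homotopic to $\xi$ with fixed ends. Critical points solve the Euler equations
\begin{equation}\label{EqEuler}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0\,,\qquad\operatorname{div}u=0\,.
\end{equation}

Ebin and Marsden \cite{EM} solved this two-point problem when $f$ is close to the identity in a strong norm. For general $f$, Shnirelman \cite{Sh85} showed that smooth minimizers may fail to exist in dimension three. In dimension two their existence is not known; see \cite{KMS}, and \cite{DHM} for recent work on the smooth problem. Brenier \cite{Br89} relaxed the problem to probability measures on paths. Minimizers then exist and share a pressure \cite{Br99,AF}. However, several particles may pass through one point with different velocities, already on the disc \cite{Br89,BFS}, so that the mean velocity solves \eqref{EqEuler} only up to a Reynolds stress. In dimension two, this relaxation also forgets how trajectories wind around each other. It is not tight \cite{Sh94}, and it does not see that the group has infinite diameter \cite{ER}.

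For this reason, Shnirelman \cite{Sh01} introduced \emph{generalized braids}. These are the generalized flows in which almost every finite family of trajectories forms the same braid as the trajectories of $\xi$ with the same starting points. A generalized braid of least action exists by compactness. The question, which goes back to \cite{Sh01} and is discussed among the open problems of \cite{KMS}, is whether such a minimal braid has a velocity field solving \eqref{EqEuler}. We know of no earlier proof, and we answer it in the affirmative.

\emph{Strategy for removing the Reynolds stress: }Our stability result parallels the approach of Di Marino, Natale, Tahraoui and Vialard \cite{DNTV} to the $H^1$ metric on $\operatorname{Diff}([0,1])$, another problem for which Brenier's relaxation is not tight. They keep the order of the particles in the relaxed problem, they allow a rough field to have many Lagrangian flows, and they show that the flow constraint then survives weak convergence of the field. What remains is to minimize a Hilbert norm over a weakly closed set. On a line, the order is a connected component of the configuration space. Its counterpart on a surface is a homotopy class of paths in that space, that is, a braid.

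The stability proof of \cite{DNTV} rests on Helly's theorem, whose conclusion fails here (Remark \ref{RemShear}). We replace it by a topological fact. Two ordered trajectories on a line cannot cross; two trajectories of a generalized braid can, but they must then meet a second time, and the arcs between the two meetings can be exchanged without changing the braid. Many such exchanges produce fine zigzags, whose limit has less action.

Let $\B(\xi)$ be the set of generalized braids with finite action; the precise definitions are in Section \ref{SecStability}. From now on, $\xi$ may be any continuous isotopy of area-preserving homeomorphisms, starting at the identity, whose trajectories have finite total action. We prove the following.

\begin{theorem}\label{ThMain}
The action has minimizers in $\B(\xi)$. Every minimizer $\mu$ is a Lagrangian flow of a field $u\in L^\infty([0,1],L^2(M))$: for $\mu$-almost every path $\gamma$,
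\[
\dot\gamma(t)=u(t,\gamma(t))\ \text{ for a.e. }t\,,\qquad\gamma(1)=f(\gamma(0))\,.
\]
The field $u$ is weakly divergence-free and tangent to the boundary, it solves \eqref{EqEuler} in the sense of distributions, and $\|u(t)\|_{L^2}$ is almost everywhere constant. Its action is at most that of every smooth competitor in \eqref{EqAction}.
\end{theorem}

The stability statement behind it does not involve minimality. Let $\mathcal U(\xi)$ be the set of fields in $L^2([0,1]\times M)$ which have a Lagrangian flow in $\B(\xi)$.

\begin{theorem}\label{ThStability}
The mean velocity of every element of $\B(\xi)$ belongs to $\mathcal U(\xi)$. The set $\mathcal U(\xi)$ is sequentially weakly closed in $L^2([0,1]\times M)$.
\end{theorem}

Finally, we compare minimal braids with some smooth solutions. We do not prove that a minimal braid is induced by a family of maps, nor that its action equals the smooth infimum; see Section \ref{SecPerspectives}.

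\section{Stability of braided flows}\label{SecStability}

We begin with the topological constraint. If $M$ is the torus, put $\Sigma=M$; increments $\gamma(s)-\gamma(t)$ of a path are then computed on a lift. Otherwise, let $\Sigma$ be the plane with one point removed from each hole of $M$. Denote by $\Conf_n$ the space of ordered $n$-tuples of distinct points of $\Sigma$.

\begin{definition}
A \emph{strand} is a path $\gamma\in C([0,1],M)$ with $\gamma(1)=f(\gamma(0))$. Strands form a Polish space $\Gamma$ for uniform convergence. Two strands are \emph{disjoint} if they differ at every time. A tuple $(\gamma_1,\dots,\gamma_n)$ of pairwise disjoint strands is \emph{admissible} if it is homotopic in $\Conf_n$, with fixed ends, to $t\mapsto(\xi_t(\gamma_i(0)))_i$. A subset of $\Gamma$ is \emph{untangled} if all its finite tuples of pairwise disjoint strands are admissible.
\end{definition}

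Admissibility means that the loop $t\mapsto(\xi_t^{-1}(\gamma_i(t)))_i$ is contractible in $\Conf_n$. It is therefore locally constant on the open set of pairwise disjoint tuples. Hence, if the sets $Z_n$ are untangled and each element of $Z$ is the limit of a sequence $\gamma_n\in Z_n$, then $Z$ is untangled. In particular, the closure of an untangled set is untangled.

\begin{definition}
A probability measure $\mu$ on $\Gamma$ is \emph{incompressible} if $\gamma(t)$ has law $\ud x$ for every $t$. Its \emph{action} is
\[
\A(\mu)=\frac12\int_\Gamma\int_0^1|\dot\gamma|^2\ud t\ud\mu\,,
\]
the inner integral being $+\infty$ outside $H^1$. Suppose that $\mu$ is incompressible and has finite action.
\begin{itemize}
\item Its \emph{phase measure} $\nu=\ud t\ud x\,\nu_{t,x}(\mathrm dv)$ is the law of $(t,\gamma(t),\dot\gamma(t))$ under $\ud t\otimes\mu$, and its \emph{mean velocity} is $u(t,x)=\int v\ud\nu_{t,x}$.
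\item It is a \emph{Lagrangian flow} of $u$ if $\nu_{t,x}=\delta_{u(t,x)}$ almost everywhere.
\item It is a \emph{generalized braid}, $\mu\in\B(\xi)$, if its support is untangled.
\end{itemize}
\end{definition}

The trajectories of $\xi$, and those of any smooth competitor in \eqref{EqAction}, define an element of $\B(\xi)$. By the next lemma and Fubini's theorem, $\mu^{\otimes n}$-almost every tuple is pairwise disjoint. So the support is untangled if and only if almost every tuple is admissible, which is Shnirelman's condition.

\begin{lemma}\label{ThAvoid}
Let $\mu$ be incompressible with finite action and let $\eta$ be a strand of class $H^1$. Then $\mu$-almost every strand is disjoint from $\eta$.
\end{lemma}

\begin{proof}
Put $d(t,\gamma)=\operatorname{dist}(\gamma(t),\eta(t))$. If $d(0,\gamma)>r$ and $\gamma$ meets $\eta$, then $r\le\int_0^1(|\dot\gamma|+|\dot\eta|)\mathbf 1_{d<r}\ud t$. By incompressibility, $\{d<r\}$ has $\ud t\otimes\mu$-measure at most $Cr^2$. The Cauchy--Schwarz inequality gives
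\[
\mu\{d(0,\gamma)>r,\ \gamma\text{ meets }\eta\}\le\Big(C\int_{\{d<r\}}(|\dot\gamma|+|\dot\eta|)^2\ud t\ud\mu\Big)^{1/2}.
\]
The right-hand side tends to $0$ with $r$, and $d(0,\gamma)>0$ almost surely.
\end{proof}

\begin{lemma}[Compactness]\label{ThCompact}
Let $\mu_n$ be incompressible with bounded action. A subsequence converges narrowly to an incompressible measure $\mu$, and along this subsequence:
\begin{itemize}
\item[(i)] $\A(\mu)\le\liminf\A(\mu_n)$, and the mean velocities converge weakly in $L^2$ to that of $\mu$;
\item[(ii)] if all $\mu_n$ belong to $\B(\xi)$, so does $\mu$;
\item[(iii)] if all $\mu_n$ have phase measure $\nu$ and $\A(\mu)=\A(\mu_1)$, then $\mu$ has phase measure $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Bounded sets of $H^1$ are relatively compact in $\Gamma$, which gives tightness. Incompressibility passes to the limit. Let $F(t,x,v)$ be continuous, convex in $v$, and bounded below by $c|v|^2-C$ with $c>0$. By Tonelli's theorem, $\gamma\mapsto\int_0^1F(t,\gamma,\dot\gamma)\ud t$ is lower semicontinuous on $\Gamma$, so its integral is narrowly lower semicontinuous. For (i), take $F=|v|^2$, and then $F=\varepsilon|v|^2\pm\phi(t,x)\cdot v$ with $\phi$ continuous and $\varepsilon\to0$. For (iii), take $F=C|v|^2\pm\phi(t,x,v)$ with $\phi$ smooth and compactly supported and $C$ large. For (ii), note that each point of the support of $\mu$ is a limit of points of the supports of the $\mu_n$.
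\end{proof}

Both theorems follow from the next proposition, which is proved in Section \ref{SecExchange}.

\begin{proposition}\label{ThKey}
Suppose that $\mu_*\in\B(\xi)$ has mean velocity $u$ and minimizes the action among the elements of $\B(\xi)$ with mean velocity $u$. Then $\mu_*$ is a Lagrangian flow of $u$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThStability}]
Let $u$ be the mean velocity of an element of $\B(\xi)$. By Lemma \ref{ThCompact}, the action has a minimizer among the generalized braids with mean velocity $u$. By Proposition \ref{ThKey}, $u\in\mathcal U(\xi)$. Now let $u_n\in\mathcal U(\xi)$ converge weakly to a field $u$, and let $\mu_n\in\B(\xi)$ be a Lagrangian flow of $u_n$. The actions $\A(\mu_n)=\frac12\|u_n\|_{L^2}^2$ are bounded. By Lemma \ref{ThCompact}, $u$ is the mean velocity of an element of $\B(\xi)$, and the first part applies.
\end{proof}

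\begin{proof}[Proof of Theorem \ref{ThMain}]
The set $\B(\xi)$ is not empty and contains the smooth competitors. Minimizers exist by Lemma \ref{ThCompact}. By Proposition \ref{ThKey}, a minimizer $\mu$ is a Lagrangian flow of its mean velocity $u$. For $\phi\in C^1(M)$, the integral $\int\phi(\gamma(t))\ud\mu$ is constant in time. Hence $\int_Mu\cdot\nabla\phi\ud x=0$ for almost every $t$, which is the divergence and boundary condition.

Let $w(t,x)$ be smooth, divergence-free in $x$, and compactly supported in the interior of $[0,1]\times M$. Let $h_t^\varepsilon$ be the flow of $w(t,\cdot)$ at time $\varepsilon$. The map $\gamma\mapsto(t\mapsto h^\varepsilon_t(\gamma(t)))$ preserves endpoints, incompressibility and disjointness. It preserves admissibility, by the homotopy in $\varepsilon$, and so it preserves $\B(\xi)$. Differentiating the action at $\varepsilon=0$, we get
\[
0=\int_\Gamma\int_0^1\dot\gamma\cdot(\partial_tw+(\dot\gamma\cdot\nabla)w)\ud t\ud\mu=\int_0^1\int_M\big(u\cdot\partial_tw+u\otimes u:\nabla w\big)\ud x\ud t\,.
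\]
This is the weak form of \eqref{EqEuler}.

Next, let $\chi\in C_c^\infty(0,1)$ and compose all strands with the inverse of $t\mapsto t+\varepsilon\chi(t)$. This also preserves $\B(\xi)$, and the new action is $\frac12\int_0^1\|u(t)\|_{L^2}^2(1+\varepsilon\chi')^{-1}\ud t$. Thus $\int_0^1\chi'\|u(t)\|^2_{L^2}\ud t=0$, and the energy is constant.
\end{proof}

\begin{remark}[The flows do not pass to the limit]\label{RemShear}
On $\R^2/\mathbb Z^2$, the flows of the fields $u_n=\cos(\pi t)(\sin2\pi nx_2,0)$ are contractible loops, and $u_n\rightharpoonup0$. These flows converge to a generalized braid in which almost every particle moves. So, in contrast with \cite{DNTV}, the Lagrangian flow of the limit field cannot be obtained by extracting a subsequence.
\end{remark}

\begin{remark}
If the limit field in Theorem \ref{ThStability} is Lipschitz, the theorem implies that its time-one map is $f$. For smooth Hamiltonian fields whose stream functions converge uniformly, this is a known consequence of the non-degeneracy of Hofer's metric \cite{Ho}. We use no symplectic topology.
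\end{remark}

\section{Exchange of strands and decrease of the action}\label{SecExchange}

In this section we prove Proposition \ref{ThKey}. Exchanging two minimizing curves between two intersections is a classical device, see for instance \cite{Ba}. One usually concludes by rounding the resulting corners. This is not allowed here, because other strands are in the way. Instead, we create corners in a positive proportion of $N$ short time intervals and let $N\to\infty$.

The difficulty is that we do not control the second meeting, where an exchange may erase corners created before. We therefore mark corners with random bits, and we only exchange strands whose marks are complementary. An exchange then creates two marked corners and erases at most one.

Let $\nu$ be the phase measure of $\mu_*$, and let $\mathcal M$ be the set of elements of $\B(\xi)$ with phase measure $\nu$. Assume that the proposition fails. Then, for some $\kappa>0$, the function
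\[
q(t)=\int_M\nu_{t,x}\otimes\nu_{t,x}\{|v-v'|\ge8\kappa\}\ud x
\]
has positive integral. Fix an integer $N$ and put $\delta=1/N$, $t_k=k\delta$, $I_k=[t_k,t_{k+1}]$. Let $I_k'$ be the middle half of $I_k$ and let $q_k$ be the mean of $q$ on $I_k'$. For a strand $\gamma$, set
\[
a_k(\gamma)=\frac{\gamma(t_{k+1})-\gamma(t_k)}{\delta}\,,\quad e_k(\gamma)=\frac1\delta\int_{I_k}|\dot\gamma-a_k(\gamma)|^2\ud t\,,\quad g_k=\min\Big(1,\frac{2e_k}{\kappa^2}\Big)\,.
\]

\begin{definition}
Let $t\in I_j$. A strand $\gamma$ is \emph{straight at $t$} if
\[
|\gamma(s)-\gamma(t)-(s-t)a_j(\gamma)|\le\kappa|s-t|\qquad\text{for all }s\in I_j\,.
\]
Two strands $\alpha,\beta$ \emph{cross at $t$} if both are straight at $t$, $\alpha(t)=\beta(t)$ and $|a_j(\alpha)-a_j(\beta)|\ge6\kappa$.
\end{definition}

The uncentered maximal function on the line is of weak type $(1,1)$ with constant $2$. Applied to $|\dot\gamma-a_j(\gamma)|^2\mathbf 1_{I_j}$, this gives
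\begin{equation}\label{EqMaximal}
|\{t\in I_j:\gamma\text{ is not straight at }t\}|\le\delta\,g_j(\gamma)\,.
\end{equation}
Suppose that $\alpha,\beta$ cross at $t\in I_j'$ and that, on $I_j$, a strand $\gamma$ follows one of them before $t$ and the other after $t$. Its mean velocities on these two subintervals differ by at least $4\kappa$. Hence $e_j(\gamma)\ge\frac14\cdot\frac34(4\kappa)^2$, and
\begin{equation}\label{EqCorner}
g_j(\gamma)=1\,.
\end{equation}

\subsection*{Adding one strand at a time}
Fix $\mu\in\B(\xi)$, with support $S$. A \emph{scaffold} is a countable untangled set of pairwise disjoint $H^1$ strands whose closure contains $S$. Scaffolds exist: by Lemma \ref{ThAvoid}, we can pick successively, in each nonempty set of a countable base of $S$, an $H^1$ strand disjoint from the previous ones. For a finite set $Q$ of pairwise disjoint strands, put
\[
X_Q=\{(s,x)\in[0,1]\times\Sigma:x\ne\eta(s)\text{ for all }\eta\in Q\}\,.
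\]
Fix $t\in I_j'$ and a scaffold $Y$. Let $\alpha,\beta$ be disjoint from all strands of $Y$, with $\alpha(t)=\beta(t)$. We denote by $G_Y(\alpha,\beta)$ the set of times $s$ such that $\alpha(s)=\beta(s)$ and, for every finite $Q\subset Y$, the graphs of $\alpha$ and $\beta$ between $t$ and $s$ are homotopic in $X_Q$ with fixed ends. This is a relatively closed condition on $(\alpha,\beta,s)$, and it involves only the arcs between $t$ and $s$. In particular, the event that $G_Y(\alpha,\beta)$ meets an interval $[s_1,s_2]$ is a Borel condition on the restrictions of $\alpha,\beta$ to $[0,\max(t,s_2)]$.

All the topology we need is in the following lemma, proved in Appendix \ref{SecAppendix}.

\begin{lemma}[Second meeting]\label{ThSecond}
There is a Borel set $S_0\subset S$ of full $\mu$-measure, made of $H^1$ strands disjoint from those of $Y$, such that for all $\alpha,\beta\in S_0$ which cross at $t$:
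\begin{itemize}
\item[(i)] $G_Y(\alpha,\beta)\setminus\{t\}$ is compact, nonempty and disjoint from $I_j$;
\item[(ii)] if $s$ belongs to this set, and $\gamma$ is either of the two strands obtained by exchanging the arcs of $\alpha$ and $\beta$ between $t$ and $s$, then $Y\cup\{\gamma\}$ is a scaffold.
\end{itemize}
\end{lemma}

The exceptional set concerns each strand separately, so the lemma applies to any coupling of $\mu$ with itself. Note also that $Y\cup\{\alpha\}$ is a scaffold for every $\alpha\in S_0$, because $\overline Y$ is untangled and contains $S$.

The lemma does not allow us to perform all exchanges at once, since the new strands could be tangled with each other. We avoid this by a greedy selection in the manner of Blackwell \cite{Bl}.

\begin{lemma}[Selection]\label{ThSelection}
Let $E$ be a finite set and let $(\sigma_Y)$ be a tight family of probability measures on $\Gamma\times E$, indexed by the scaffolds. Suppose that $Y\cup\{\gamma\}$ is a scaffold for $\sigma_Y$-almost every $(\gamma,b)$. Then some narrow limit of convex combinations of the $\sigma_Y$ has a first marginal with untangled support.
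\end{lemma}

\begin{proof}
Let $(\phi_l)_{l\ge1}$ be continuous functions on $\Gamma\times E$, bounded by $1$, which determine narrow convergence. Put $\Phi=(2^{-l}\phi_l)_l$, a map into the unit ball of $\ell^2$. Start from a scaffold $Y_0$ and from $R_0=0\in\ell^2$.

Given $Y_n$ and $R_n$, the map $D_n=\Phi-\int\Phi\ud\sigma_{Y_n}$ has zero mean under $\sigma_{Y_n}$. So there is a point $z_{n+1}$, with strand $\gamma_{n+1}$, such that $Y_{n+1}=Y_n\cup\{\gamma_{n+1}\}$ is a scaffold and $\langle R_n,D_n(z_{n+1})\rangle\le0$. Set $R_{n+1}=R_n+D_n(z_{n+1})$. Then $|R_n|^2\le4n$, so $R_n/n\to0$.

Along a subsequence, $\frac1n\sum_{i<n}\sigma_{Y_i}$ converges narrowly. The empirical measures of $z_1,\dots,z_n$ have the same limit. Its first marginal is therefore supported in the closure of $\bigcup_nY_n$, which is untangled.
\end{proof}

\subsection*{Accumulating corners}
\begin{definition}
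A \emph{marked braid of rank $j$} is a probability measure $\hat\mu$ on tuples $(\gamma,b_j,\dots,b_{N-1})\in\Gamma\times\{0,1\}^{N-j}$ whose first marginal is in $\mathcal M$ and such that, for $j\le k<N$,
\begin{equation}\label{EqFresh}
b_k\text{ is uniform and independent of }(\gamma|_{[0,t_k]},b_j,\dots,b_{k-1})\,.
\end{equation}
The \emph{score} of a probability measure on such tuples is $\Psi(\hat\mu)=\sum_{k\ge j}\int b_k\,g_k(\gamma)\ud\hat\mu$.
\end{definition}

Condition \eqref{EqFresh} says that $2b_k-1$ is orthogonal to all bounded continuous functions of the listed variables. It is thus stable under convex combinations and narrow limits.

\begin{lemma}\label{ThStep}
For every marked braid $\hat\mu$ of rank $j+1$, there is a marked braid $\hat\mu'$ of rank $j$ with $\Psi(\hat\mu')\ge\Psi(\hat\mu)+q_j/20$.
\end{lemma}

\begin{proof}
Let $\mu$ be the first marginal of $\hat\mu$, and let $\bar g=\int g_j\ud\mu$.

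\emph{Choice of the time: }For $t\in I_j'$, draw $x$ with law $\ud x$, and then two independent strands with law $\mu(\,\cdot\mid\gamma(t)=x)$. Let $P(t)$ be the probability that they cross at $t$, and let $n(t)=\mu\{\gamma\text{ is not straight at }t\}$. A strand which is straight and differentiable at $t$ satisfies $|\dot\gamma(t)-a_j(\gamma)|\le\kappa$. Since $\mu$ has phase measure $\nu$, it follows that $P(t)\ge q(t)-2n(t)$ for almost every $t$. By \eqref{EqMaximal}, the mean of $n$ on $I_j'$ is at most $2\bar g$. We can therefore fix $t\in I_j'$ such that
\begin{equation}\label{EqTime}
P(t)+4\bar g\ge q_j\,.
\end{equation}

\emph{The coupling: }Draw independently $x$ with law $\ud x$ and uniform bits $b=(b_{j+1},\dots,b_{N-1})$, and put $\bar b=(1-b_k)_{k>j}$. Given $(x,b)$, draw independently
\[
\alpha\sim\hat\mu(\,\cdot\mid\gamma(t)=x,\ \text{bits}=b)\,,\qquad\beta\sim\hat\mu(\,\cdot\mid\gamma(t)=x,\ \text{bits}=\bar b)\,.
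\]
By \eqref{EqFresh}, for each $k>j$, the bits $(b_k,\dots,b_{N-1})$ are uniform under $\hat\mu$ and independent of $(\gamma|_{[0,t_k]},b_{j+1},\dots,b_{k-1})$. In particular, all the bits are jointly independent of $\gamma(t)$. Moreover, the conditional law of $\gamma|_{[0,t_k]}$ given $\gamma(t)$ and all the bits does not depend on $b_k,\dots,b_{N-1}$. This has three consequences:
\begin{itemize}
\item[(a)] both $(\alpha,b)$ and $(\beta,\bar b)$ have law $\hat\mu$;
\item[(b)] for $k>j$, $b_k$ is independent of $(\alpha|_{[0,t_k]},\beta|_{[0,t_k]},b_{j+1},\dots,b_{k-1})$;
\item[(c)] $\alpha$ and $\beta$ cross at $t$ with probability $P(t)$, because this event depends only on their restrictions to $[0,t_{j+1}]$.
\end{itemize}
Draw one more independent uniform bit $b_j$, and give this same bit to both strands.

\emph{The exchange: }Let $Y$ be a scaffold for $\mu$, and let $G=G_Y(\alpha,\beta)$. By (a), Lemma \ref{ThSecond} applies almost surely. We distinguish three cases.
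\begin{enumerate}
\item The strands do not cross at $t$. We change nothing.
\item They cross, and $G$ meets $[0,t_j]$. Let $s=\max(G\cap[0,t_j])$. We exchange the arcs over $[s,t]$, whatever the value of $b_j$, and leave the bits in place.
\item They cross, and $G$ does not meet $[0,t_j]$. Let $s=\min(G\cap[t_{j+1},1])$. If $b_j=0$, we change nothing. If $b_j=1$, we exchange the arcs over $[t,s]$, together with the bits of those indices $k$ for which $t<t_k<s$.
\end{enumerate}
We then choose one of the two resulting marked strands with an independent fair coin, and we call its law $\sigma_Y$. The scaffold hypothesis of Lemma \ref{ThSelection} holds by Lemma \ref{ThSecond}. At almost every time, an exchange only permutes the two pairs (position, velocity). Hence the first marginal of $\sigma_Y$ is incompressible and has phase measure $\nu$. In particular, the family $(\sigma_Y)$ is tight.

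\emph{Independence of the bits: }We check \eqref{EqFresh} for $\sigma_Y$. It holds for $k=j$, because the output on $[0,t_j]$ is defined without using $b_j$. For $k>j$, let $\mathcal F_k$ be generated by $\alpha|_{[0,t_k]}$, $\beta|_{[0,t_k]}$, the bits $b_j,\dots,b_{k-1}$ and the coin. The case which occurs, the event $\{s\le t_k\}$, and the value of $s$ on this event are $\mathcal F_k$-measurable. So are the output on $[0,t_k]$ and its bits of index less than $k$. Its bit of index $k$ is $b_k$ or $1-b_k$, according to an $\mathcal F_k$-measurable choice. By (b), this bit is uniform and independent of $\mathcal F_k$.

\emph{The score: }Add the quantities $\sum_{k\ge j}b_kg_k$ for the two resulting marked strands, subtract the quantities $\sum_{k>j}b_kg_k$ for $(\alpha,b)$ and $(\beta,\bar b)$, divide by two, and average over $b_j$. Call the result $\Delta$. By (a), $\Psi(\sigma_Y)-\Psi(\hat\mu)=\mathbb E\Delta$.

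In case (1), $\Delta=\frac14(g_j(\alpha)+g_j(\beta))$. In case (2), nothing changes after time $t$, and $\Delta=\frac12$ by \eqref{EqCorner}. Consider case (3) with $b_j=1$. The interval $I_j$ contributes $2$, by \eqref{EqCorner}. On an interval $I_k$, $k>j$, which does not contain $s$ in its interior, the two pairs (arc, bit) are at most permuted. On the remaining interval, if there is one, we lose at most
\[
b_k\,g_k(\alpha)+(1-b_k)\,g_k(\beta)\le1\,.
\]
Thus $\Delta\ge\frac14(2-1)$ in case (3).

Altogether, $\Delta\ge\frac14$ when the strands cross, and $\Delta\ge\frac18(g_j(\alpha)+g_j(\beta))$ always. So $\mathbb E\Delta\ge\frac14\max(P(t),\bar g)$, and \eqref{EqTime} gives
\begin{equation}\label{EqGain}
\Psi(\sigma_Y)\ge\Psi(\hat\mu)+\frac{q_j}{20}\,.
\end{equation}

\emph{The limit: }Let $\hat\mu'$ be the limit of convex combinations $\sigma_n$ given by Lemma \ref{ThSelection}, and let $\mu'$ be its first marginal. Condition \eqref{EqFresh} passes to the limit. The support of $\mu'$ is untangled, and by Lemma \ref{ThCompact}, $\mu'$ is incompressible, has mean velocity $u$ and satisfies $\A(\mu')\le\A(\mu_*)$. Equality holds by minimality of $\mu_*$. By Lemma \ref{ThCompact}(iii), $\mu'\in\mathcal M$.

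It remains to pass to the limit in the score. Consider the function
\[
\frac2{\kappa^2\delta}\int_0^1|\dot\gamma|^2\ud t-\sum_{k\ge j}b_kg_k=\frac2{\kappa^2}\sum_{k=0}^{N-1}(|a_k|^2+e_k)-\sum_{k\ge j}b_kg_k\,.
\]
It is nonnegative and lower semicontinuous, because $a_k$ is continuous, $e_k$ is lower semicontinuous, and $y\mapsto y-b_k\min(1,y)$ is continuous and nondecreasing. Its first term has the same integral under $\hat\mu'$ and under every $\sigma_n$. Hence $\Psi(\hat\mu')\ge\limsup\Psi(\sigma_n)$, and \eqref{EqGain} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ThKey}]
The measure $\mu_*$ is a marked braid of rank $N$ and score $0$. Apply Lemma \ref{ThStep} $N$ times and forget the bits. We obtain $\mu^N\in\mathcal M$ with $\sum_k\int g_k\ud\mu^N\ge\frac1{20}\sum_kq_k$. Put $A_N(\gamma)=\frac\delta2\sum_k|a_k(\gamma)|^2$. Since $e_k\ge\kappa^2g_k/2$,
\[
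\int A_N\ud\mu^N=\A(\mu_*)-\frac\delta2\sum_k\int e_k\ud\mu^N\le\A(\mu_*)-\frac{\kappa^2}{80}\,\delta\sum_kq_k\,.
\]
Let $N\to\infty$ along powers of $2$. The indicator of $\bigcup_kI_k'$ tends weakly-$*$ to $\frac12$, so $\delta\sum_kq_k\to\int_0^1q\ud t$. By Lemma \ref{ThCompact}, a subsequence of $\mu^N$ converges to some $\mu^\infty\in\B(\xi)$ with mean velocity $u$. The functions $A_N$ are continuous and nonnegative, and they increase to $\frac12\int_0^1|\dot\gamma|^2\ud t$ along powers of $2$. Therefore
\[
\A(\mu^\infty)\le\liminf\int A_N\ud\mu^N\le\A(\mu_*)-\frac{\kappa^2}{80}\int_0^1q\ud t\,,
\]
which contradicts the minimality of $\mu_*$.
\end{proof}

\section{Rigid rotations are minimizing for all times}

We now compare minimal braids with Brenier's minimizers. Suppose that $M$ is a convex planar domain and that $\xi$ is the flow of a smooth solution of \eqref{EqEuler} with $\nabla^2p\le c\operatorname{Id}$, where $c<\pi^2$. By \cite{Br89}, $\xi$ is the only minimizer among all incompressible measures on $\Gamma$. It is then the only minimal braid, and Theorem \ref{ThMain} returns the classical solution. For long times the two problems differ. The computation below is the classical mean winding formula, see \cite{GG}.

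\begin{proposition}
Let $M$ be the unit disc, let $\theta\in\R$, and let $\xi_t$ be the rotation of angle $\theta t$. Then $\xi$ is the only minimizer in $\B(\xi)$, and its action is $\theta^2/4$.
\end{proposition}

\begin{proof}
Let $\mu\in\B(\xi)$. Almost every pair of strands is admissible, and so
\[
\int_0^1\frac{(\alpha-\beta)^\perp\cdot(\dot\alpha-\dot\beta)}{|\alpha-\beta|^2}\ud t=\theta\,.
\]
We integrate against $\mu\otimes\mu$. Fubini's theorem applies because $\int_M|x-y|^{-1}\ud y$ is bounded. For the normalized area, $\int_M(x-y)|x-y|^{-2}\ud y=x$, whence $2\iint\gamma^\perp\cdot\dot\gamma\ud t\ud\mu=\theta$. As $\int_M|x|^2\ud x=\frac12$, we obtain
\[
\A(\mu)=\frac{\theta^2}4+\frac12\int_\Gamma\int_0^1|\dot\gamma-\theta\gamma^\perp|^2\ud t\ud\mu\,.\qedhere
\]
\end{proof}

For $\theta=\pi$, the half-sum of the rotations by $\pi t$ and $-\pi t$ minimizes Brenier's problem \cite{Br89}. Its mean velocity vanishes, although $f=-\operatorname{id}$. So both of our theorems fail without the braiding constraint.

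\section{Perspectives}\label{SecPerspectives}
We have shown that the braiding of trajectories makes the flow constraint weakly closed in dimension two, as their order does in dimension one, and that minimal braids are therefore weak solutions of the Euler equations. Two questions are left open. The first is whether the relaxation is tight for smooth $\xi$. If it is, Theorem \ref{ThStability} shows that every minimizing sequence for \eqref{EqAction} has a subsequence which converges strongly in $L^2$ to a solution of \eqref{EqEuler}. The second is the regularity of the minimizing field. A field in $L^2$ may have many integral curves through one point, and we do not know whether a minimal braid is induced by measure-preserving maps at intermediate times.

\appendix
\section{Crossing strands meet twice}\label{SecAppendix}

We use the theorem of Fadell and Neuwirth \cite{FN}: forgetting the last point defines a locally trivial bundle $\Conf_{n+1}\to\Conf_n$, whose fiber is $\Sigma$ minus $n$ points. These fibers and $\Sigma$ are aspherical, so $\pi_2(\Conf_n)=0$ by induction. If $Q$ is a tuple of $n$ pairwise disjoint strands, then $X_Q$ is the pull-back of this bundle along $Q$, and it is a trivial bundle over $[0,1]$. Two facts follow.
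\begin{itemize}
\item[(T1)] The universal cover $\tilde X_Q$ is homeomorphic to $[0,1]\times\R^2$ by a map which preserves time.
\item[(T2)] The map $\iota_Q:X_Q\to\Conf_{n+1}$, $(s,x)\mapsto(Q(s),x)$, is injective on fundamental groups.
\end{itemize}
Below, strands are identified with their graphs.

\begin{proof}[Proof of Lemma \ref{ThSecond}]
\emph{The set $S_0$: }Let $K$ be the closed set of strands of $S$ which are straight at $t$, and let $(U_i)$ be a countable base of $\Gamma$. The set $E_i=\{\gamma(t):\gamma\in K\cap U_i\}$ is analytic, hence Lebesgue measurable. Let $Z\subset M$ be a Borel null set which contains, for every $i$, the points of $E_i$ that are not density points of $E_i$. Let $S_0$ consist of the $H^1$ strands $\gamma\in S$ which are disjoint from those of $Y$ and satisfy $\gamma(t)\notin Z$. It has full measure, by Lemma \ref{ThAvoid} and incompressibility. Fix $\alpha,\beta\in S_0$ which cross at $t$, and put $x=\alpha(t)$.

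\emph{Proof of (ii): }Let $Q\subset Y$ be finite. The new strand $\gamma$ is homotopic in $X_Q$, with fixed ends, to $\alpha$ or to $\beta$. The tuples $(Q,\alpha)$ and $(Q,\beta)$ are admissible, because $\overline Y$ is untangled. Composing the homotopy with $\iota_Q$ shows that $(Q,\gamma)$ is admissible. Moreover, $\gamma$ is of class $H^1$ and disjoint from the strands of $Y$.

\emph{Reduction of (i): }For a finite $Q\subset Y$, lift $\alpha,\beta$ to $\tilde X_Q$ so that $\tilde\alpha(t)=\tilde\beta(t)$, and let $G_Q=\{s:\tilde\alpha(s)=\tilde\beta(s)\}$. These sets are compact, they decrease as $Q$ grows, and their intersection is $G_Y(\alpha,\beta)$. For $s\in I_j$, the increments of $\alpha$ and $\beta$ between $t$ and $s$ differ by at least $4\kappa|s-t|$, so $G_Q\cap I_j=\{t\}$. Thus the sets $G_Q\setminus\{t\}$ are compact, and it suffices to show that each of them is nonempty. Suppose, on the contrary, that $G_Q=\{t\}$ for some $Q$.

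\emph{A tube around $\beta$: }Choose an open disc $B\subset\Sigma$ centered at $x$ and an interval $J=[t-\tau,t+\tau]\subset I_j$ such that $J\times B\subset X_Q$ and $\alpha(J)\cup\beta(J)\subset B$. For small $\rho<\kappa\tau$, the tube
\[
T=\{(s,y):\operatorname{dist}(y,\beta(s))<\rho\}
\]
is a disc bundle contained in $X_Q$, and its part over $J$ lies in $J\times B$. Let $\tilde T$ be its lift containing $\tilde\beta$. Since $G_Q=\{t\}$, we can take $\rho$ so small that $\tilde T$ does not meet $\tilde\alpha$ at times $|s-t|\ge\tau$.

Choose a basic neighborhood $U_i$ of $\beta$ so small that every $\beta'\in U_i$ lies in $T$ and satisfies $|a_j(\beta')-a_j(\beta)|\le\kappa$. We also require that any two starting points of strands of $U_i$, both different from $\alpha(0)$, can be joined by a path $c$ in $M\setminus\{\alpha(0)\}$ for which $\{0\}\times c$ and $\{1\}\times f(c)$ lie in $T$. This is possible because $M$ is a topological surface, possibly with boundary, and $f$ is continuous.

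\emph{Passing on both sides of $\alpha$: }Take coordinates in which $w=a_j(\beta)-a_j(\alpha)$ points along the positive horizontal axis. The point $x$ is a density point of $E_i$. So there are $\beta_\pm\in K\cap U_i$ such that the vectors $z_\pm=\beta_\pm(t)-x$ are nonzero and make an angle less than $\pi/6$ with $(0,\pm1)$. By straightness, for $s\in J$,
\[
\beta_\pm(s)-\alpha(s)=z_\pm+(s-t)(w+r_\pm(s))\,,\qquad|r_\pm(s)|\le3\kappa\le|w|/2\,.
\]
The vector $w+r_\pm(s)$ makes an angle at most $\pi/6$ with $w$. Hence, over $J$, the path $\beta_+-\alpha$ meets the vertical axis only above the origin, and $\beta_--\alpha$ meets it only below. This property is open for uniform convergence. By Lemma \ref{ThAvoid}, we can thus replace $\beta_\pm$ by nearby strands of $S\cap U_i$ which keep this property and are disjoint from $\alpha$ at all times. The tuples $(Q,\alpha,\beta_\pm)$ are then pairwise disjoint and contained in $\overline Y$, so they are admissible.

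\emph{A contractible loop: }Join $\beta_+(0)$ to $\beta_-(0)$ by a path $c$ as above. Let $\ell\subset T$ be the loop made of $\beta_+$, $\{1\}\times f(c)$, $\beta_-$ reversed, and $\{0\}\times c$ reversed. It lies in $X_R$, where $R=(Q,\alpha)$. By admissibility, $\iota_R(\ell)$ is homotopic to the boundary of the square
\[
(s,\theta)\mapsto\big(\xi_s(R(0)),\xi_s(c(\theta))\big)\,,
\]
so it is contractible. By (T2), $\ell$ is contractible in $X_R=X_Q\setminus\alpha$. Lifting the contraction, we see that the lift $\tilde\ell\subset\tilde T$ is contractible in $\tilde X_Q\setminus\tilde\alpha$.

\emph{The same loop winds once: }Let $\ell'$ be the loop made of $\beta_+|_J$, $\beta_-|_J$ reversed, and two segments at the times $t\pm\tau$. The parts of $\tilde T$ over $[0,t-\tau]$ and $[t+\tau,1]$ are simply connected and do not meet $\tilde\alpha$. So $\tilde\ell$ is freely homotopic in $\tilde X_Q\setminus\tilde\alpha$ to the lift of $\ell'$ in $\tilde T$.

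Since $\rho<\kappa\tau$, the slice of $T$ at time $t-\tau$ lies strictly to the left of $\alpha(t-\tau)$, and the slice at time $t+\tau$ lies strictly to the right of $\alpha(t+\tau)$. In between, $\beta_+$ passes above $\alpha$ and $\beta_-$ passes below. Thus $\ell'$ has winding number $\pm1$ around $\alpha$. It is therefore freely homotopic in $(J\times B)\setminus\alpha$ to a small circle around $x$ in $\{t\}\times B$.

Lift this homotopy to the copy of $J\times B$ which contains $\tilde\alpha(t)$. In the coordinates of (T1), the circle lifts to a Jordan curve surrounding $\tilde\alpha(t)$ in $\{t\}\times\R^2$. The map $(s,z)\mapsto z-\tilde\alpha(s)$, from $\tilde X_Q\setminus\tilde\alpha$ to $\R^2\setminus\{0\}$, has degree $\pm1$ on this curve. So $\tilde\ell$ is not contractible in $\tilde X_Q\setminus\tilde\alpha$. This contradiction proves (i).
\end{proof}

\begin{thebibliography}{99}
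\bibitem{AF} L. Ambrosio and A. Figalli. Geodesics in the space of measure-preserving maps and plans. \emph{Arch. Ration. Mech. Anal.}, 194:421--462, 2009.
\bibitem{Ar} V. Arnold. Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits. \emph{Ann. Inst. Fourier}, 16:319--361, 1966.
\bibitem{Ba} V. Bangert. Mather sets for twist maps and geodesics on tori. \emph{Dynamics Reported}, 1:1--56, 1988.
\bibitem{BFS} M. Bernot, A. Figalli and F. Santambrogio. Generalized solutions for the Euler equations in one and two dimensions. \emph{J. Math. Pures Appl.}, 91:137--155, 2009.
\bibitem{Bl} D. Blackwell. An analog of the minimax theorem for vector payoffs. \emph{Pacific J. Math.}, 6:1--8, 1956.
\bibitem{Br89} Y. Brenier. The least action principle and the related concept of generalized flows for incompressible perfect fluids. \emph{J. Amer. Math. Soc.}, 2:225--255, 1989.
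\bibitem{Br99} Y. Brenier. Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations. \emph{Comm. Pure Appl. Math.}, 52:411--452, 1999.
\bibitem{DNTV} S. Di Marino, A. Natale, R. Tahraoui and F.-X. Vialard. Metric completion of $\operatorname{Diff}([0,1])$ with the $H^1$ right-invariant metric. arXiv preprint, June 2019.
\bibitem{DHM} T. D. Drivas, P. Heslin and G. Misio{\l}ek. Distance geometry and a hydrodynamical Hopf--Rinow criterion. arXiv:2610.03926, 2026.
\bibitem{EM} D. Ebin and J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.}, 92:102--163, 1970.
\bibitem{ER} Y. Eliashberg and T. Ratiu. The diameter of the symplectomorphism group is infinite. \emph{Invent. Math.}, 103:327--340, 1991.
\bibitem{FN} E. Fadell and L. Neuwirth. Configuration spaces. \emph{Math. Scand.}, 10:111--118, 1962.
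\bibitem{GG} J.-M. Gambaudo and \'E. Ghys. Enlacements asymptotiques. \emph{Topology}, 36:1355--1379, 1997.
\bibitem{Ho} H. Hofer. On the topological properties of symplectic maps. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:25--38, 1990.
\bibitem{KMS} B. Khesin, G. Misio{\l}ek and A. Shnirelman. Geometric hydrodynamics in open problems. \emph{Arch. Ration. Mech. Anal.}, 247, Paper No. 15, 2023.
\bibitem{Sh85} A. Shnirelman. The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid. \emph{Mat. Sb.}, 128:82--109, 1985.
\bibitem{Sh94} A. Shnirelman. Generalized fluid flows, their approximation and applications. \emph{Geom. Funct. Anal.}, 4:586--620, 1994.
\bibitem{Sh01} A. Shnirelman. Diffeomorphisms, braids and flows. In R. L. Ricca, editor, \emph{An Introduction to the Geometry and Topology of Fluid Flows}. Kluwer, 2001.
\end{thebibliography}
\end{document}
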